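\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\out}{\operatorname{out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Stab}{\operatorname{Stab}}

\title[Commensurability of 3--manifold groups]{The commensurability problem for 3--manifold groups via fibre ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Behrstock and Neumann showed that all closed non-geometric graph manifold groups are quasi-isometric. We classify these groups up to commensurability: two of them are commensurable exactly when an explicit finite linear system, read off from the JSJ decompositions, has a solution with prescribed positivity. More generally, we show that commensurability of the fundamental groups of two closed oriented $3$--manifolds is decidable, provided that one of them has no prime summand glued entirely from arithmetic hyperbolic pieces. For non-geometric manifolds whose pieces are all hyperbolic but not all arithmetic, we also prove that quasi-isometry implies commensurability.
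\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fundamental groups of closed $3$--manifolds can be compared at three levels of precision. Their classification up to isomorphism is algorithmic, thanks to geometrisation; see \cite{AFW:decision,Kuperberg}. Their classification up to quasi-isometry is known in most cases, and Behrstock and Neumann showed that all closed non-geometric graph manifolds fall into a single class \cite{BN:graph,BN:nongeometric}. Between these two lies \emph{commensurability}: when do two groups have isomorphic subgroups of finite index?

This question has stayed open even for graph manifolds, whose groups are otherwise well understood. For instance, Hagen, Russell, Sisto and Spriano showed that they all carry equivariant hierarchically hyperbolic structures \cite{HRSS}, and Wise and Wu--Ye recently showed that they are all linear \cite{Wise:linear,WuYe}. Other properties, such as virtual cocompact cubulation \cite{HagenPrzytycki}, depend on the gluing maps, and so distinguish some commensurability classes. Neumann \cite{Neumann:comm} began a systematic study of these classes and found numerical invariants. To our knowledge, no general criterion was known, nor an algorithm. A search will find a common finite cover if there is one, so the difficulty is to certify that there is none.

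We solve the problem for all closed oriented $3$--manifolds outside one family. Call a closed irreducible $3$--manifold \emph{arithmetically glued} if it is non-geometric and every piece of its geometric decomposition is an arithmetic hyperbolic manifold.

\begin{thmi}[Theorem~\ref{thm:main}]\label{thmi:main}
There is an algorithm that takes triangulations of closed oriented $3$--manifolds $M$ and $M'$, where no prime summand of $M$ is arithmetically glued, and decides whether $\pi_1M$ and $\pi_1M'$ are commensurable.
\end{thmi}

The excluded case remains open; Remark~\ref{rem:arithmetic} explains where our argument stops.

\subsection{The classification of graph manifolds}
For graph manifolds the answer is explicit. After passing to a finite cover, we may assume that each piece has the form $\Sigma_v\times S^1$, with $\Sigma_v$ oriented and of positive genus. We then call the manifold \emph{tidy}. Write $\out(v)$ for the set of oriented edges leaving the vertex $v$ of the JSJ graph. Let $\chi_v=\chi(\Sigma_v)$, let $k_v\in\Q$ be the charge of the piece (recalled in Section~\ref{subsec:JSJ}), and let $p_e\geq1$ be the intersection number of the two fibres in the torus of the edge $e$. Put
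\[
\kappa_v=\frac{k_v}{|\chi_v|},\qquad a_e=\frac1{p_e|\chi_v|}\quad\text{for }e\in\out(v).
\]
Primed vertices and edges will always belong to $M'$.

\begin{thmi}[Section~\ref{subsec:graph}]\label{thmi:graph}
Two tidy graph manifolds $M,M'$ have a common finite cover, with both covering maps preserving orientation, if and only if there are rational $2\times2$ matrices $W_{e,e'}$, not all zero, and vectors $U_{v,v'}\in\Q^2$, such that for all $v,v'$ and all $e\in\out(v)$, $e'\in\out(v')$:
\begin{enumerate}[\upshape(i)]
\item $W_{e,e'}$ is zero or has four positive entries, and $W_{\bar e,\bar e'}=W_{e,e'}^{\top}$;
\item $\displaystyle\sum_{f'\in\out(v')}W_{e,f'}\binom10=a_eU_{v,v'}$\ \ and\ \ $\displaystyle\sum_{f\in\out(v)}W_{f,e'}\binom01=a_{e'}U_{v,v'}$;
\item $(\kappa_{v'},\,-\kappa_v)\,W_{e,e'}=0$.
\end{enumerate}
This can be tested in time polynomial in the size of the two labelled graphs.
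\end{thmi}

Reversing the orientation of $M'$ negates every $\kappa_{v'}$ and changes nothing else. So two applications of Theorem~\ref{thmi:graph} determine whether $\pi_1M$ and $\pi_1M'$ are commensurable.

\subsection{Comparison with quasi-isometry}
For graph manifolds, quasi-isometry forgets all of the data in Theorem~\ref{thmi:graph}. When the pieces are hyperbolic, the opposite happens.

\begin{thmi}[Theorem~\ref{thm:QI}]\label{thmi:QI}
Let $M,M'$ be closed oriented irreducible non-geometric $3$--manifolds. Suppose that all pieces of $M$ are hyperbolic and at least one is not arithmetic. If $\pi_1M$ and $\pi_1M'$ are quasi-isometric, then they are commensurable.
\end{thmi}

Behrstock and Neumann classified these manifolds up to quasi-isometry in \cite{BN:nongeometric}. They obtained commensurability under a conjecture on covers of cusps, together with a restriction on the minimal graph that they attach to $M$. Wise's work supplies the covers that we need (Theorem~\ref{thm:characteristic}), and Theorem~\ref{thmi:QI} has no restriction on the graph.

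\subsection{Proof ingredients: gluing equations and fibre ratios}
A common cover of $M$ and $M'$ is assembled from common covers of their pieces. We first show that the assembly is possible exactly when certain linear gluing equations have a non-negative solution (Proposition~\ref{prop:gluing}). This strategy goes back to Leighton's theorem on graphs \cite{Leighton}; see \cite{Shepherd} for versions with prescribed local symmetry. Casals-Ruiz, Kazachkov and Zakharov used related linear systems to obstruct commensurability of right-angled Artin groups defined by trees \cite{CKZ}.

In our setting the gluing equations have infinitely many unknowns, for two reasons. The main work is to reduce to finitely many.

The first reason is that a common cover of two Seifert pieces has a parameter $r\in\Q^*$, the ratio of the degrees of the two coverings on the fibre. In \cite{HRSS}, the torus between two Seifert pieces is given coordinates by two quasi-lines, one for each fibre. In the corresponding exact coordinates a commensuration is a diagonal matrix, whose entries are the \emph{fibre ratios} of the two pieces. The charge, which the quasimorphisms of \cite{HRSS} absorb, determines $|r|$ when it is non-zero. At a chargeless piece $r$ is free, and it may have to differ between lifts of the same piece. However, the equations at each piece are affine in the fibre ratios of its neighbours. So only the moments $1,r,\tilde r,r\tilde r$ of the two ratios at a torus matter. These moments are the four entries of $W_{e,e'}$.

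The second reason is that an arithmetic piece has infinitely many commensurations. We show that only finitely many can occur once the scale is controlled at one cusp. That a non-arithmetic piece rigidifies its neighbours in this way is an idea from \cite{BN:nongeometric}. We show that a Seifert piece does so too, because the Euler characteristic of its base bounds its fibre ratio.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and collects the results that we quote. In Section~\ref{sec:statements} we reduce Theorem~\ref{thmi:main} to the non-geometric irreducible case. Section~\ref{sec:gluing} sets up the gluing equations. Section~\ref{sec:Seifert} treats Seifert pieces and proves Theorem~\ref{thmi:graph}. Section~\ref{sec:hyperbolic} treats hyperbolic pieces and completes the algorithm. Theorem~\ref{thmi:QI} is proved in Section~\ref{sec:QI}.

\section{Preliminaries}\label{sec:prelim}

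Manifolds are compact, connected and oriented, and covers are finite. Two closed aspherical $3$--manifolds have commensurable fundamental groups if and only if they have a common cover \cite{AFW}. A common cover is \emph{oriented} if both covering maps preserve orientation. Thus $M$ and $M'$ have a common cover exactly when $M$ has an oriented common cover with $M'$ or with $-M'$.

\subsection{The JSJ decomposition}\label{subsec:JSJ}

\begin{defn}
A closed irreducible non-geometric $3$--manifold is \emph{tidy} if each JSJ piece is either hyperbolic or of the form $\Sigma\times S^1$, where $\Sigma$ is an oriented surface of positive genus.
\end{defn}

Every closed irreducible non-geometric $3$--manifold has a tidy cover. Covers of a tidy manifold are tidy, and their JSJ decompositions are the lifted ones. See \cite{Hempel,AFW}. Being arithmetically glued is a commensurability invariant.

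Let $M$ be tidy, with pieces $M_v$. An edge $e\in\out(v)$ of the JSJ graph corresponds to a boundary torus $T_e$ of $M_v$, which we give the boundary orientation. The reverse edge $\bar e$ corresponds to the same torus with the opposite orientation. Put
\[
\Lambda_e=\Lambda_{\bar e}=H_1(T_e;\Z),\qquad H_e=H_{\bar e}=\Lambda_e\otimes\Q .
\]

For each Seifert piece fix an oriented product structure $M_v=\Sigma_v\times S^1$, and put $\chi_v=\chi(\Sigma_v)<0$. For $e\in\out(v)$, the boundary circle $c_e$ of $\Sigma_v$ and the fibre $h_e$ form an oriented basis of $\Lambda_e$. Call $e$ \emph{inner} if both of its endpoints are Seifert. In this case
\begin{equation}\label{eq:gluing}
h_{\bar e}=b_ec_e+q_eh_e
\end{equation}
for integers $b_e\neq0$ and $q_e$. Computing the intersection of the two fibres from both sides gives $b_{\bar e}=b_e$. We put $p_e=|b_e|$. Call a vertex $v$ \emph{inner} if every edge leaving it is inner. Its \emph{charge} is then
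\[
k_v=\sum_{e\in\out(v)}\frac{q_e}{b_e},
\]
and we put $\kappa_v=k_v/|\chi_v|$.

\subsection{Covers with prescribed boundary}

\begin{lem}[{\cite[Lemma 3.2]{Neumann:immersed}}]\label{lem:surface}
Let $\Sigma$ be a surface of positive genus with non-empty boundary, and let $d\ge1$. Fix a partition of $d$ for each boundary circle. If the total number of parts is congruent to $d\chi(\Sigma)$ modulo $2$, then $\Sigma$ has a connected $d$--fold cover whose boundary circles have the given parts as their degrees.
\end{lem}

For Seifert pieces the next statement follows from Lemma~\ref{lem:surface}. For hyperbolic pieces it is a consequence of Wise's Dehn filling theorem for cusped hyperbolic $3$--manifolds.

\begin{thm}[{\cite{Wise:hierarchy}; see \cite[Proposition 4.2]{DLW}}]\label{thm:characteristic}
Let $M$ be tidy. There is $F_0\geq1$ such that, for every positive multiple $F$ of $F_0$, each piece $M_v$ has a cover in which every boundary torus over $T_e$ corresponds to the subgroup $F\Lambda_e$, for every $e\in\out(v)$.
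\end{thm}

\subsection{Algorithms and hyperbolic manifolds}\label{subsec:algorithms}
We use the following standard facts.

From a triangulation one can compute the prime and JSJ decompositions, the geometry of each piece, the Seifert and gluing invariants, and the holonomy of each hyperbolic piece, with algebraic matrix entries. The homeomorphism problem is decidable. See \cite{JacoTollefson,Manning,Kuperberg} and the survey \cite{AFW:decision}. For cusped hyperbolic manifolds one can compute the canonical ideal cell decomposition. Hence one can list the isometries between two such manifolds, and the lifts of the cusp neighbourhoods that meet a given ball in $\HH^3$.

Arithmeticity of a hyperbolic $3$--manifold can be read off from its invariant trace field, its invariant quaternion algebra and the integrality of its traces. The field and the algebra, up to complex conjugation, determine the commensurability class of an arithmetic manifold \cite[Theorems 8.3.2 and 8.4.1]{MaclachlanReid}. A cusped arithmetic manifold is commensurable with the Bianchi orbifold of its invariant trace field $K$. Up to conjugacy, its parabolic points are then $\mathbb P^1(K)$ and its commensurator in $\mathrm{PGL}_2(\mathbb C)$ is $\mathrm{PGL}_2(K)$.

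Finally, the commensurator of a non-arithmetic lattice in $\mathrm{PGL}_2(\mathbb C)$ is a lattice \cite{Margulis}, and there is an explicit lower bound $v_0>0$ for the covolume of a lattice \cite{Meyerhoff}. If $\Gamma,\Gamma'$ are commensurable non-arithmetic lattices, they lie in the same commensurator, so
\begin{equation}\label{eq:Margulis}
[\Gamma:\Gamma\cap\Gamma']\leq\vol(\HH^3/\Gamma')/v_0 .
\end{equation}

\section{Statements of the main results}\label{sec:statements}

The following is our main technical result. We prove it in Section~\ref{subsec:algorithm}, and here deduce Theorem~\ref{thmi:main} from it.

\begin{thm}\label{thm:tidy}
There is an algorithm that takes tidy manifolds $M,M'$, where $M$ is not arithmetically glued, and decides whether they have an oriented common cover.
\end{thm}

\begin{cor}\label{cor:aspherical}
There is an algorithm that takes closed aspherical $3$--manifolds $M,M'$, where $M$ is not arithmetically glued, and decides whether they have a common cover.
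\end{cor}

\begin{proof}
Being geometric, and the geometry itself, are commensurability invariants. If both manifolds are non-geometric, find tidy covers by enumeration and apply Theorem~\ref{thm:tidy} with both orientations of $M'$. Otherwise we may assume that they have the same geometry.
\begin{itemize}
\item Each of $\mathbb E^3$, Nil, $\HH^2\times\mathbb R$ and $\widetilde{\mathrm{SL}}_2$ gives a single commensurability class. The class of a Sol manifold is determined by the real quadratic field generated by the eigenvalues of the monodromy of a torus bundle covering it. See \cite{Neumann:comm}.
\item Arithmetic hyperbolic manifolds are compared using the invariants in Section~\ref{subsec:algorithms}. If $M$ is hyperbolic and non-arithmetic, then \eqref{eq:Margulis} bounds both degrees of a smallest common cover, and we solve finitely many homeomorphism problems.\qedhere
\end{itemize}
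\end{proof}

Call a commensurability class $\mc K$ of closed aspherical $3$--manifolds \emph{flexible} if it contains a torus bundle or the product of a surface with a circle, and \emph{rigid} otherwise. By \cite{WangWu,YuWang}, any two coverings between the same two manifolds in a rigid class have equal degree. Fix $N_0$ in a rigid class $\mc K$. For $N\in\mc K$, the number
\[
\nu(N)=\deg(\widehat N\to N_0)/\deg(\widehat N\to N)
\]
therefore does not depend on the common cover $\widehat N$. It is multiplicative under covers, and can be computed by searching for $\widehat N$. For a closed $3$--manifold $M$, let $\nu_{\mc K}(M)$ be the sum of $\nu$ over the prime summands of $M$ in $\mc K$. If $\pi_1M$ has infinitely many ends, then its rational Euler characteristic $\chi(\pi_1M)$ is negative.

\begin{prop}\label{prop:sums}
Suppose that $G=\pi_1M$ and $G'=\pi_1M'$ have infinitely many ends. They are commensurable if and only if the same classes occur among the aspherical prime summands of $M$ and of $M'$, and
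\[
\nu_{\mc K}(M)/\chi(G)=\nu_{\mc K}(M')/\chi(G')\quad\text{for every rigid class }\mc K.
\]
\end{prop}

\begin{proof}
In a cover of $M$ of degree $n$, the aspherical summands are covers of those of $M$, with total degree $n$ over each. The Euler characteristic is also multiplied by $n$. By uniqueness of the Grushko decomposition, the conditions are necessary.

Conversely, suppose that they hold. They are unchanged by passing to covers, so by residual finiteness we may assume that $G$ and $G'$ are torsion-free and have $\Z$ as a free factor. We choose sufficiently divisible integers $n,n'$ with $n\chi(G)=n'\chi(G')$.

For each class $\mc K$ that occurs, choose $N_{\mc K}$ covering all summands of $M$ and $M'$ in $\mc K$. We claim that, for some $m_{\mc K}$, a union of $m_{\mc K}$ copies of $N_{\mc K}$ covers the summands of $M$ in $\mc K$ with total degree $n$ over each, and also covers those of $M'$ with total degree $n'$ over each. If $\mc K$ is rigid, take
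\[
m_{\mc K}=n\,\nu_{\mc K}(M)/\nu(N_{\mc K})=n'\nu_{\mc K}(M')/\nu(N_{\mc K}).
\]
If $\mc K$ is flexible, choose $N_{\mc K}$ to be a torus bundle or a product, so that it covers itself with degree $4$. If it covers a summand with degree $d$, then it also does so with degree $4^jd$ for every $j$. Mixing two such degrees, we can reach total degree $n$ with $\lambda n/d$ copies, for any prescribed rational $\lambda\in(0,1]$, once $n$ is sufficiently divisible. The same holds for $M'$. Since the ratio $n/n'$ is fixed, we can choose the two values of $\lambda$ so that the total numbers of copies agree. This proves the claim.

These covers define an action of each one-ended free factor of $G$ on $n$ points. Let one infinite cyclic free factor act by an $n$--cycle, and the others trivially. A point stabiliser has index $n$. By Kurosh's theorem it is the free product of a free group and $m_{\mc K}$ copies of $\pi_1N_{\mc K}$ for each $\mc K$. The rank of the free group is determined by the Euler characteristic $n\chi(G)$. The same construction gives an isomorphic subgroup of index $n'$ in $G'$.
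\end{proof}

\begin{thm}\label{thm:main}
There is an algorithm that takes closed oriented $3$--manifolds $M,M'$, where no prime summand of $M$ is arithmetically glued, and decides whether $\pi_1M$ and $\pi_1M'$ are commensurable.
\end{thm}

\begin{proof}
The prime decompositions give the numbers of ends, which must agree. Groups with no ends form one class, as do groups with two ends. In the one-ended case apply Corollary~\ref{cor:aspherical}. In the remaining case, use that corollary to compare each aspherical summand of $M$ with every aspherical summand of $M$ and $M'$. If the same classes occur on both sides, compute the numbers $\nu_{\mc K}$ and apply Proposition~\ref{prop:sums}.
\end{proof}

\section{Gluing equations for common covers}\label{sec:gluing}

From now on $M$ and $M'$ are tidy. Determinants of linear maps $H_e\to H_{e'}$ are computed in oriented bases of $\Lambda_e$ and $\Lambda_{e'}$.

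\begin{defn}[Slots and weightings]
A \emph{slot} is a triple $\sigma=(e,e',L)$, where $e,e'$ are oriented edges of $M,M'$ and $L\colon H_e\to H_{e'}$ is linear with $\det L>0$. We say that $\sigma$ lies \emph{over} $e$ and over $e'$. Its \emph{reverse} is $\bar\sigma=(\bar e,\bar e',L)$, which has the same determinant. A \emph{weighting} is a finite formal sum $t=\sum t_\sigma\sigma$ with $t_\sigma\in\Q_{\geq0}$. It is \emph{balanced} if it is non-zero and $t_\sigma=t_{\bar\sigma}$ for all $\sigma$.
\end{defn}

\begin{defn}[Correspondences]
A \emph{correspondence} between pieces $M_v$ and $M'_{v'}$ is a manifold $P$ with orientation-preserving coverings $\pi\colon P\to M_v$ and $\pi'\colon P\to M'_{v'}$. Suppose that a boundary torus $S$ of $P$ covers $T_e$ with degree $t(S)$ and $T_{e'}$ with degree $t'(S)$. Its slot is $\sigma(S)=(e,e',\pi'_*\pi_*^{-1})$, which has determinant $t'(S)/t(S)$. The \emph{boundary} of $P$ is the weighting
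\[
\partial P=\sum_S t(S)\,\sigma(S).
\]
A weighting is \emph{realisable} if it is a non-negative rational combination of boundaries of correspondences.
\end{defn}

The two pieces in a correspondence are both Seifert or both hyperbolic. Replacing $P$ by a cover of degree $j$ multiplies $\partial P$ by $j$.

\begin{prop}[Gluing]\label{prop:gluing}
The manifolds $M$ and $M'$ have an oriented common cover if and only if there is a balanced realisable weighting.
\end{prop}

\begin{proof}
Let $N$ be an oriented common cover. The JSJ decompositions of $M$ and $M'$ both lift to that of $N$, so after an isotopy each piece of $N$ is a correspondence. The sum of their boundaries is balanced, because each torus of $N$ contributes equally to a slot and to its reverse.

Conversely, suppose that $\sum_i\lambda_i\partial P_i$ is balanced, where $\lambda_i>0$. Choose a multiple $F$ of the constant $F_0$ of Theorem~\ref{thm:characteristic} such that $F\Lambda_e\subseteq\pi_*H_1(S;\Z)$ whenever $S$ is a boundary torus of some $P_i$ over $T_e$. If $P_i$ covers $M_v$, replace it by a component of its fibre product over $M_v$ with the cover given by Theorem~\ref{thm:characteristic}. This rescales $\partial P_i$, and we rescale $\lambda_i$ to compensate. Now every boundary torus over $T_e$ corresponds to $F\Lambda_e$, and so has degree $F^2$ over $T_e$.

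Clear denominators and take $\lambda_i$ copies of $P_i$. By balance, the number of boundary tori with slot $\sigma$ equals the number with slot $\bar\sigma$. Pair them off. Paired tori are isomorphic covers of $T_e$, and we glue them by an isomorphism of covers. The maps $\pi$ make each component $N$ of the result a cover of $M$.

On a glued torus $S$ with slots $(e,e',L)$ and $(\bar e,\bar e',L)$, the two maps $\pi'$ are coverings of $T_{e'}$. Both induce $L\pi_*$ on homology, so they differ by a homeomorphism of $S$ isotopic to the identity. After a change in a collar of $S$, they agree. They send the two sides of $S$ to the two sides of $T_{e'}$, so they combine to an orientation-preserving covering $N\to M'$.
\end{proof}

\section{Seifert pieces and fibre ratios}\label{sec:Seifert}

\subsection{Boundaries of Seifert correspondences}
Let $v,v'$ be Seifert vertices and let $r\in\Q^*$. A slot $\sigma=(e,e',L)$ with $e\in\out(v)$ and $e'\in\out(v')$ has \emph{type} $(v,v',r)$ if $Lh_e=rh_{e'}$. We call $r$ its \emph{fibre ratio}, and define $s_\sigma,u_\sigma\in\Q$ by
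\[
Lc_e=s_\sigma c_{e'}+u_\sigma h_{e'} .
\]
Since $\det L=rs_\sigma$ is positive, $s_\sigma$ has the sign of $r$.

\begin{lem}\label{lem:Seifert}
All boundary slots of a correspondence between Seifert pieces have the same type. A weighting $t$ supported on slots of type $(v,v',r)$ is realisable if and only if there is $D\geq0$ such that
\begin{enumerate}[\upshape(a)]
\item $\sum_{\sigma\text{ over }e}t_\sigma=D$ for every $e\in\out(v)$;
\item $\sum_{\sigma\text{ over }e'}t_\sigma|s_\sigma|=D\chi_v/\chi_{v'}$ for every $e'\in\out(v')$;
\item $\sum_\sigma t_\sigma u_\sigma=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be a correspondence, with degrees $D$ over $M_v$ and $D'$ over $M'_{v'}$. Each covering makes $P$ a circle bundle over a surface. In both cases the fibre generates the centre of $\pi_1P$, and the quotient by the centre is the fundamental group of the base. A generator of the centre maps to $f>0$ times the fibre of $M_v$ and to $f'$ times the fibre of $M'_{v'}$. So every boundary slot has fibre ratio $r=f'/f$. Comparing Euler characteristics of the bases gives $D\chi_v/f=D'\chi_{v'}/|f'|$.

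Condition (a) counts the degree over $T_e$. Counting the degree over $T_{e'}$ gives $\sum t_\sigma|r||s_\sigma|=D'=|r|D\chi_v/\chi_{v'}$, which is (b). For (c), consider the oriented surface $\pi^{-1}(\Sigma_v\times\{1\})$. Its boundary meets a torus $S$ over $T_e$ in a class that $\pi_*$ sends to $t(S)c_e$. Applying $\pi'_*$, we find that $\sum t_\sigma Lc_e=0$ in $H_1(\Sigma_{v'}\times S^1;\Q)$. The fibre coordinate of this equation is (c). The three conditions are linear in $(t,D)$, so they hold for every realisable weighting of this type.

Conversely, suppose that $t\neq0$ satisfies them. Choose $m\geq1$ such that all $ms_\sigma$ and $mu_\sigma$ on the support of $t$ are integers. Choose $j\geq1$ such that all $n_\sigma=jt_\sigma$ are even integers. By (a) and (b), the numbers $d=mjD$ and $d'=mjD\chi_v/\chi_{v'}$ are even integers. Lemma~\ref{lem:surface} then provides two connected covers.
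\begin{itemize}
\item A $d$--fold cover of $\Sigma_v$ having, for each $\sigma=(e,e',L)$, exactly $n_\sigma$ boundary circles labelled $\sigma$, each of degree $m$ over $c_e$.
\item A $d'$--fold cover of $\Sigma_{v'}$ having, for each $\sigma=(e,e',L)$, exactly $n_\sigma$ boundary circles labelled $\sigma$, each of degree $m|s_\sigma|$ over $c_{e'}$.
\end{itemize}
These surfaces have the same number of boundary circles, and the same Euler characteristic $d\chi_v=d'\chi_{v'}$. Identify them by a homeomorphism that respects the labels, and that preserves orientation exactly when $r>0$. We obtain one surface $\Sigma$ with coverings $\theta\colon\Sigma\to\Sigma_v$ and $\theta'\colon\Sigma\to\Sigma_{v'}$. They send a circle labelled $\sigma$ to $mc_e$ and to $ms_\sigma c_{e'}$ respectively.

By (c), there is a map $\phi\colon\Sigma\to S^1$ of degree $mu_\sigma$ on each circle labelled $\sigma$. Choose an integer $f\geq1$ with $rf\in\Z$. On $P=\Sigma\times S^1$, define
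\[
\pi(x,z)=(\theta(x),z^f),\qquad\pi'(x,z)=(\theta'(x),z^{rf}\phi(x)).
\]
Both maps are orientation-preserving coverings. A boundary torus labelled $\sigma$ has slot $\sigma$, and has degree $mf$ over $T_e$. Hence $\partial P=mfj\,t$.
\end{proof}

Suppose that a slot $\sigma=(e,e',L)$ has positive weight in a balanced realisable weighting. Then $\sigma$ and $\bar\sigma$ both occur in boundaries of correspondences. So $e$ is inner if and only if $e'$ is. If they are inner, then $\sigma$ and $\bar\sigma$ have fibre ratios $r$ and $\tilde r$. These determine $L$, because the two fibres span $H_e$, and we write $\sigma=\langle e,e';r,\tilde r\rangle$. By \eqref{eq:gluing},
\begin{equation}\label{eq:su}
s_\sigma=\tilde r\,\frac{b_{e'}}{b_e},\qquad u_\sigma=s_\sigma\frac{q_{e'}}{b_{e'}}-r\,\frac{q_e}{b_e}.
\end{equation}
In particular, $\langle e,e';r,\tilde r\rangle$ is a slot exactly when $r\tilde r\,b_eb_{e'}>0$. Its reverse is $\langle\bar e,\bar e';\tilde r,r\rangle$.

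\begin{lem}\label{lem:inner}
Let $v,v'$ be inner vertices, and let $t\neq0$ be supported on slots $\langle e,e';r,\tilde r\rangle$ of one type $(v,v',r)$. Then $t$ is realisable if and only if there is $D>0$ such that \textup{(a)} holds and
\begin{enumerate}
\item[\upshape(b$'$)] $\sum_{\sigma\text{ over }e'}t_\sigma|\tilde r|/p_e=D\chi_v/(\chi_{v'}p_{e'})$ for every $e'\in\out(v')$;
\item[\upshape(c$'$)] $\kappa_{v'}=|r|\kappa_v$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:su}, condition (b) is equivalent to (b$'$). Given (a) and (b), the same formulas give
\[
\sum_\sigma t_\sigma u_\sigma=\operatorname{sign}(r)\,D\frac{\chi_v}{\chi_{v'}}k_{v'}-rDk_v=\operatorname{sign}(r)\,D|\chi_v|\bigl(\kappa_{v'}-|r|\kappa_v\bigr).\qedhere
\]
\end{proof}

\subsection{Graph manifolds}\label{subsec:graph}

\begin{proof}[Proof of Theorem~\ref{thmi:graph}]
Write $[\rho]$ for the column vector $(1,\rho)^\top$. All vertices and edges are inner.

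\textbf{Necessity.} By Proposition~\ref{prop:gluing}, an oriented common cover gives a balanced realisable weighting $t$. For each type $(v,v',r)$, the part of $t$ of that type satisfies Lemma~\ref{lem:inner} with some constant $D_{v,v',r}$, which we take to be $0$ if that part is zero. Put
\[
W_{e,e'}=\sum_{\sigma=\langle e,e';r,\tilde r\rangle}\frac{t_\sigma}{p_e}\,[\,|r|\,]\,[\,|\tilde r|\,]^\top,\qquad U_{v,v'}=|\chi_v|\sum_rD_{v,v',r}\,[\,|r|\,].
\]
Condition (i) follows from balance and $p_{\bar e}=p_e$. Multiplying (a) and (b$'$) by $[\,|r|\,]$ and summing over $r$ gives the two equations in (ii). Condition (iii) follows from (c$'$).

\textbf{Sufficiency.} Take a solution of (i)--(iii) and a rational $\delta\in(0,1)$. Define
\[
R_{v,v'}=\begin{cases}\{\kappa_{v'}/\kappa_v\}&\text{if }\kappa_v\kappa_{v'}>0,\\ \{\delta,\delta^{-1}\}&\text{if }\kappa_v=\kappa_{v'}=0,\\ \emptyset&\text{otherwise.}\end{cases}
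\]
The vectors $[\rho]$, for $\rho\in R_{v,v'}$, are linearly independent. Let $e$ run from $v$ to $w$, and $e'$ from $v'$ to $w'$. By (i) and (iii), the columns of $W_{e,e'}$ lie in the span of these vectors; in the third case they vanish. The same holds for the rows, using $R_{w,w'}$. So there is a unique expansion
\[
W_{e,e'}=\sum_{\rho\in R_{v,v'}}\ \sum_{\tilde\rho\in R_{w,w'}}\omega(e,e';\rho,\tilde\rho)\,[\rho][\tilde\rho]^\top .
\]
By uniqueness, $\omega(\bar e,\bar e';\tilde\rho,\rho)=\omega(e,e';\rho,\tilde\rho)$.

We claim that all coefficients are non-negative when $\delta$ is small. Each has the form $\ell W_{e,e'}\tilde\ell^\top$, where $\ell,\tilde\ell$ are row vectors dual to the two families. For a one-element family we can take the row $(1,0)$. The rows dual to $[\delta],[\delta^{-1}]$ are
\[
\frac1{1-\delta^2}(1,-\delta)\quad\text{and}\quad\frac{\delta}{1-\delta^2}(-\delta,1).
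\]
So each coefficient is a positive multiple of a quantity that tends to an entry of $W_{e,e'}$ as $\delta\to0$. If $W_{e,e'}\neq0$, that entry is positive. This proves the claim, and we fix such a $\delta$.

By (ii), we can write $U_{v,v'}=|\chi_v|\sum_{\rho\in R_{v,v'}}D_\rho[\rho]$. Comparing coefficients of $[\rho]$ in (ii) gives
\begin{equation}\label{eq:coefficients}
\sum_{e',\tilde\rho}\omega(e,e';\rho,\tilde\rho)=\frac{D_\rho}{p_e},\qquad\sum_{e,\tilde\rho}\tilde\rho\,\omega(e,e';\rho,\tilde\rho)=\frac{D_\rho\chi_v}{\chi_{v'}p_{e'}} .
\end{equation}
There are two slots $\langle e,e';r,\tilde r\rangle$ with $|r|=\rho$ and $|\tilde r|=\tilde\rho$, one for each sign of $r$. Give both the weight $p_e\,\omega(e,e';\rho,\tilde\rho)$. The resulting weighting is balanced. For each type, \eqref{eq:coefficients} gives (a) and (b$'$), while (c$'$) holds by the definition of $R_{v,v'}$. Lemma~\ref{lem:inner} and Proposition~\ref{prop:gluing} now give an oriented common cover.

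\textbf{Complexity.} Consider the cone of solutions to the equations in (i)--(iii) for which all $W_{e,e'}$ are non-negative. Use linear programming to find the entries that vanish on the whole cone. Set to zero every matrix containing such an entry, and repeat until no new matrix is affected. No solution of (i)--(iii) is lost in this process. At the end, a sum of solutions makes every remaining matrix positive. So (i)--(iii) is solvable exactly when some matrix remains. The number of rounds is at most the number of matrices.
\end{proof}

\begin{example}[Two pieces; compare \cite{Neumann:comm}]
Suppose that $M$ has two pieces $v,w$, and that every JSJ torus joins $v$ to $w$. Put $S=\sum_{e\in\out(v)}1/p_e$. Let $M'$ be of the same form. The system splits into two independent systems, one for each bijection between the vertices. Consider the one that matches $v$ with $v'$, and let $W$ be the sum of the matrices $W_{e,e'}$ over $\out(v)\times\out(v')$. By (ii), $W$ must be a multiple of
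\[
\bigl(S/|\chi_w|,\ S'/|\chi_{w'}|\bigr)^\top\bigl(S/|\chi_v|,\ S'/|\chi_{v'}|\bigr).
\]
For such a $W$, the matrices $W_{e,e'}=W/(p_ep_{e'}SS')$ solve (ii). So, by (iii), the unordered pair
\[
\left\{\frac{k_v\chi_w}{\chi_vS},\ \frac{k_w\chi_v}{\chi_wS}\right\},
\]
up to a simultaneous change of sign, is a complete commensurability invariant among these manifolds.
\end{example}

\section{Hyperbolic pieces and the algorithm}\label{sec:hyperbolic}

\subsection{Finitely many hyperbolic correspondences}
Let $M_v$ and $M'_{v'}$ be hyperbolic pieces, with holonomy groups $\Gamma$ and $\Gamma'$. Suppose that $g$ is an orientation-preserving isometry of $\HH^3$ for which $\Gamma$ and $g^{-1}\Gamma'g$ are commensurable. Then $\Gamma\cap g^{-1}\Gamma'g$ defines a correspondence $P_g$, which depends only on the double coset $\Gamma'g\Gamma$. By Mostow--Prasad rigidity, every correspondence $P$ between these pieces is a cover of some $P_g$, up to homotopy of the two maps. We call $\Gamma'g\Gamma$ the \emph{class} of $P$. Then $\partial P$ is a multiple of $\partial P_g$, and the linear map in each boundary slot is a similarity between the Euclidean structures of the two cusps.

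\begin{lem}\label{lem:nonarithmetic}
If $M_v$ is not arithmetic, then there are finitely many classes of correspondences between $M_v$ and $M'_{v'}$, and they can be listed.
\end{lem}

\begin{proof}
By \eqref{eq:Margulis}, both degrees of $P_g$ are computably bounded. List the covers of $M_v$ and $M'_{v'}$ within these bounds, and the isometries between them.
\end{proof}

\begin{lem}[One cusp controls the piece]\label{lem:three}
Let $M_v$ be arithmetic, let $e\in\out(v)$, and let $B\geq1$. One can compute a finite set containing the class of every correspondence between $M_v$ and $M'_{v'}$ whose boundary slots over $e$ all have determinant at least $1/B$.
\end{lem}

\begin{proof}
There are no correspondences unless $M'_{v'}$ is arithmetic with the same invariant trace field, so assume that it is. By Section~\ref{subsec:algorithms}, any orientation-preserving isometry $g$ that sends three parabolic points of $\Gamma$ to parabolic points of $\Gamma'$ then defines a correspondence $P_g$. We can compute $P_g$ by coset enumeration. So it is enough to find a finite set of candidates for $g$.

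In each of the two pieces choose disjoint embedded cusp neighbourhoods, with all bounding tori in both pieces of the same area. Their lifts are families of disjoint horoballs $Z_\xi$ and $Z'_{\xi'}$, indexed by the parabolic points. Fix $o\in\HH^3$ and distinct parabolic points $\xi_1,\xi_2,\xi_3$ of $\Gamma$ that represent the cusp $e$.

Suppose that $P_g$ satisfies the determinant bound, and let $S$ be its boundary torus corresponding to $\xi_i$. The horoballs $Z_{\xi_i}$ and $g^{-1}Z'_{g\xi_i}$ have the same centre. The areas of their boundaries modulo $\pi_1S$ are in the ratio $t(S):t'(S)$, and $t'(S)/t(S)\geq1/B$. So $g^{-1}Z'_{g\xi_i}$ contains all points at depth at least $\frac12\log B$ in $Z_{\xi_i}$. Hence
\[
d(go,Z'_{g\xi_i})\leq\varrho:=\max_j d(o,Z_{\xi_j})+\tfrac12\log B\qquad(i=1,2,3).
\]
A point within $\varrho$ of two disjoint horoballs of the family is within $\varrho$ of the complement of the open horoballs. The group $\Gamma'$ acts cocompactly on this complement. So, after multiplying $g$ on the left by an element of $\Gamma'$, the point $go$ lies in a fixed ball of computable radius. Only finitely many horoballs come within $\varrho$ of this ball, and they can be listed. Finally, $g$ is determined by the three points $g\xi_i$.
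\end{proof}

Call a family of correspondences \emph{closed} if, whenever a slot occurs in the boundary of a member, its reverse also occurs in the boundary of a member. If $\sum\lambda_i\partial P_i$ is balanced and all $\lambda_i$ are positive, then the $P_i$ form a closed family.

\begin{lem}[Seifert pieces control their neighbours]\label{lem:neighbour}
One can compute $B\geq1$, depending only on $M$ and $M'$, with the following property. Let $P$ be a Seifert member of a closed family. Then every boundary slot of $P$ over an edge leading to a hyperbolic piece has determinant at least $1/B$.
\end{lem}

\begin{proof}
Let the boundary slots of $P$ have type $(v,v',r)$. Let $E\subseteq\out(v)$ and $E'\subseteq\out(v')$ be the sets of edges leading to hyperbolic pieces, and assume that $E\neq\emptyset$. Since the family is closed, a boundary slot $\sigma=(e,e',L)$ of $P$ has $e\in E$ if and only if $e'\in E'$. In this case $L$ is a similarity for the Euclidean structures coming from the hyperbolic sides. Normalise these structures to have area one. Then
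\[
\det L=r^2\,\|h_{e'}\|^2/\|h_e\|^2 .
\]
There are finitely many edges, so $C^{-1}r^2\leq\det L\leq Cr^2$ for a computable constant $C$. In particular $|s_\sigma|\leq C|r|$. Summing Lemma~\ref{lem:Seifert}(b) over $E'$ and Lemma~\ref{lem:Seifert}(a) over $E$ gives
\[
|E'|\,D\chi_v/\chi_{v'}\leq C|r|\,|E|\,D .
\]
As $E'\neq\emptyset$, this is a computable positive lower bound for $|r|$. It gives one for $\det L$.
\end{proof}

\begin{prop}\label{prop:finite}
Suppose that $M$ is not arithmetically glued. One can compute a finite set $\mc H$ of hyperbolic correspondences such that every hyperbolic member of every closed family has the class of a member of $\mc H$.
\end{prop}

\begin{proof}
We construct the members over a hyperbolic vertex $v$ by induction on the distance from $v$ to the set of Seifert and non-arithmetic vertices. This set is non-empty by hypothesis. At distance zero, use Lemma~\ref{lem:nonarithmetic} for each $v'$.

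Otherwise, choose $e\in\out(v)$ leading to a vertex $w$ at smaller distance. Let $\sigma$ be a boundary slot over $e$ of a member of a closed family. Then $\bar\sigma$ is a boundary slot of a member over $w$. If $w$ is Seifert, Lemma~\ref{lem:neighbour} bounds its determinant from below. If $w$ is hyperbolic, then $\bar\sigma$ belongs to a finite set that has already been computed, which again gives a lower bound. Now apply Lemma~\ref{lem:three} for each $v'$.
\end{proof}

\subsection{The algorithm}\label{subsec:algorithm}
Assume that $M$ is not arithmetically glued, and fix $\mc H$ as in Proposition~\ref{prop:finite}. Let $\mc S_0$ be the finite set of boundary slots of members of $\mc H$ and their reverses. For rational $\delta\in(0,1)$, let $\mc T_\delta$ be the finite set consisting of
\begin{itemize}
\item the types of those slots in $\mc S_0$ that have a type;
\item the types $(v,v',\pm\kappa_{v'}/\kappa_v)$, where $v,v'$ are inner and $\kappa_v\kappa_{v'}>0$;
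\item the types $(v,v',\pm\delta)$ and $(v,v',\pm\delta^{-1})$, where $v,v'$ are inner and $\kappa_v=\kappa_{v'}=0$.
\end{itemize}
Let $\mc S_\delta$ consist of $\mc S_0$ and all slots $\sigma=\langle e,e';r,\tilde r\rangle$ such that $\sigma$ and $\bar\sigma$ have types in $\mc T_\delta$.

Let $(\ast_\delta)$ be the following problem. Find a balanced weighting of total weight one, supported on $\mc S_\delta$, that is the sum of a non-negative combination of the $\partial P$, for $P\in\mc H$, and of one weighting satisfying (a)--(c) for each type in $\mc T_\delta$. This is a finite system of linear equations and inequalities.

\begin{lem}[Two fibre ratios suffice]\label{lem:two}
If $(\ast_\delta)$ is solvable for some $\delta$, then $M$ and $M'$ have an oriented common cover. If they have one, then $(\ast_\delta)$ is solvable for all sufficiently small $\delta$.
\end{lem}

\begin{proof}
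The first statement follows from Lemma~\ref{lem:Seifert} and Proposition~\ref{prop:gluing}.

For the second, let $t$ be a balanced realisable weighting. By Proposition~\ref{prop:finite}, its hyperbolic part is a combination of the $\partial P$ with $P\in\mc H$. So every slot in its support over a non-inner edge lies in $\mc S_0$. Consider a type $(v,v',r)$ that occurs in $t$. If $v$ is not inner, then by (a) some slot of this type in the support lies over a non-inner edge, so the type is in $\mc T_\delta$. If $v$ is inner, then so is $v'$, by (b). By (c$'$), either the type is in $\mc T_\delta$, or $\kappa_v=\kappa_{v'}=0$. In the latter case call the type \emph{free}.

Take $\delta$ so small that $\delta\leq|r|\leq\delta^{-1}$ for each of the finitely many free types that occur. For each type $\tau=(v,v',r)$ that occurs, define a rational probability measure $\mu_\tau$ with mean $r$, as follows. If $\tau$ is free, $\mu_\tau$ is supported on $\operatorname{sign}(r)\{\delta,\delta^{-1}\}$. Otherwise it is the point mass at $r$.

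Now modify $t$. Suppose that $\sigma=\langle e,e';r,\tilde r\rangle$ has type $\tau$ and that $\bar\sigma$ has type $\tilde\tau$. Replace $t_\sigma\sigma$ by
\[
\sum_{x,y}t_\sigma\,\mu_\tau(x)\,\mu_{\tilde\tau}(y)\,\langle e,e';x,y\rangle .
\]
Leave the slots over non-inner edges unchanged. The new weighting is balanced and supported on $\mc S_\delta$.

We check (a)--(c), first varying only the second ratio. By \eqref{eq:su}, the numbers $|s_\sigma|$ and $u_\sigma$ are affine functions of $\tilde r$ as long as its sign is fixed. So replacing $\tilde r$ by $\mu_{\tilde\tau}$ preserves the left-hand sides of (a)--(c) for the type $\tau$. If $\tau$ is not free, there is nothing more to check. If $\tau$ is free, we use Lemma~\ref{lem:inner}. Conditions (a) and (b$'$) do not involve $r$, and (c$'$) reads $0=0$. So for each $x$, the slots of type $(v,v',x)$ obtained from $\tau$ satisfy the conditions with constant $\mu_\tau(x)D$. Summing over $\tau$ and normalising solves $(\ast_\delta)$.
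\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tidy}]
Compute $\mc H$ by Proposition~\ref{prop:finite}. Regard $\delta$ as an indeterminate, so that $(\ast_\delta)$ becomes a finite linear system over $\Q(\delta)$. Order this field by making $\delta$ positive and smaller than every positive rational. Solvability over this ordered field can be decided by Fourier--Motzkin elimination. The elimination tests the signs of finitely many rational functions, and these signs agree with their values at all sufficiently small rational $\delta>0$. It therefore decides whether $(\ast_\delta)$ is solvable for all small $\delta$ or for no small $\delta$. By Lemma~\ref{lem:two}, this decides whether there is an oriented common cover.
\end{proof}

\begin{remark}\label{rem:arithmetic}
The hypothesis on $M$ is used only in Proposition~\ref{prop:finite}, which fails without it. Indeed, if $M=M'$ is the double of a cusped arithmetic manifold, then every $P_g$ forms a closed family together with its mirror image. Proposition~\ref{prop:gluing} still characterises commensurability for arithmetically glued manifolds, but we do not know whether it can be reduced to a finite problem.
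\end{remark}

\section{From quasi-isometries to common covers}\label{sec:QI}

\begin{thm}\label{thm:QI}
Let $M,M'$ be closed oriented irreducible non-geometric $3$--manifolds, where all pieces of $M$ are hyperbolic and at least one is not arithmetic. If $\pi_1M$ and $\pi_1M'$ are quasi-isometric, then $M$ and $M'$ have a common cover.
\end{thm}

\begin{proof}
We may assume that both manifolds are tidy. Let $X,X'$ be the Bass--Serre trees of their JSJ decompositions. Each vertex $x$ of $X$ carries a copy $\HH_x$ of $\HH^3$, on which its stabiliser $\Gamma_x$ acts as a lattice. The edges $\varepsilon$ leaving $x$ correspond to the parabolic points of $\Gamma_x$. Put $H_\varepsilon=\Stab(\varepsilon)\otimes\Q$.

By Kapovich--Leeb \cite{KapovichLeeb}, a quasi-isometry induces an isomorphism $\varphi\colon X\to X'$ and quasi-isometries between corresponding pieces, and all pieces of $M'$ are hyperbolic. By Schwartz \cite{Schwartz}, on each piece it is at bounded distance from an isometry $g_x\colon\HH_x\to\HH_{\varphi(x)}$ that makes the two lattices commensurable. On the plane of an edge $\varepsilon$, it is at bounded distance from the affine maps induced by the isometries at both endpoints. So these two isometries induce the same linear map $H_\varepsilon\to H_{\varphi(\varepsilon)}$. In particular, either all $g_x$ preserve orientation or all reverse it. Changing the orientation of $M'$ if necessary, we assume the former.

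Call an isomorphism of such trees \emph{admissible} if it is equipped with orientation-preserving isometries $g_x$ that make the lattices commensurable, respect the bijections between edges and parabolic points, and induce the same linear map at both ends of each edge. Let $\mc A$ be the group of admissible automorphisms of $X$. It contains $\pi_1M$. Identifying $X'$ with $X$ by $\varphi$, it also contains $\pi_1M'$.

\textbf{Local groups.} The isometries occurring in elements of $\mc A$ define a closed family of correspondences between pieces of $M$ and pieces of $M$. By Proposition~\ref{prop:finite}, they lie in finitely many classes. Let $C_x$ be the image of $\Stab_{\mc A}(x)$ in the isometry group of $\HH_x$. Then $C_x$ is a finite union of double cosets of $\Gamma_x$, each of which is a finite union of cosets. So $C_x$ is a lattice.

Thus each $\mc A$--orbit of vertices determines an orbifold $O=\HH_x/C_x$, which is covered by every piece of $M$ or $M'$ in that orbit. The cusps of $O$ correspond to the $\mc A$--orbits of oriented edges leaving that orbit. For an edge $\varepsilon$ leaving $x$, let $\Lambda^*_\varepsilon\subset H_\varepsilon$ be the translation lattice of the corresponding cusp stabiliser in $C_x$. The rotation group of this stabiliser is the image of $\Stab_{\mc A}(\varepsilon)$ in $\mathrm{GL}(H_\varepsilon)$. So its order $n_\varepsilon$ satisfies $n_\varepsilon=n_{\bar\varepsilon}$.

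\textbf{The weighting.} Let $m(O)$ be the sum of the degrees over $O$ of the pieces of $M'$ that belong to $O$. Whenever $M_v$ and $M'_{v'}$ belong to the same $O$, their fibre product over $O$ is a finite union of correspondences. Give each of these the coefficient $1/m(O)$, and let $t$ be the resulting realisable weighting.

For an edge $e'$ of $M'$ with lift $\varepsilon'$, put $i(e')=[\Lambda^*_{\varepsilon'}:\Lambda_{e'}]$. A slot $\sigma=(e,e',L)$ occurs in $t$ exactly when $L$ is induced by an element of $\mc A$ taking a lift of $e$ to a lift of $e'$. This condition is unchanged by reversal. Let $O$ be the orbifold at the initial vertex of $e'$, and $\bar O$ the one at its terminal vertex. The boundary tori with slot $\sigma$ are indexed by $\Lambda^*_{\varepsilon'}/(L\Lambda_e+\Lambda_{e'})$. Each has degree $[L\Lambda_e+\Lambda_{e'}:\Lambda_{e'}]$ over $T_e$. Hence
\[
t_\sigma=i(e')/m(O),\qquad t_{\bar\sigma}=i(\bar e')/m(\bar O).
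\]

\textbf{Balance.} The quotient $i(e')/i(\bar e')$ is the ratio of the covolumes of $\Lambda^*_{\bar\varepsilon'}$ and $\Lambda^*_{\varepsilon'}$. It therefore depends only on the $\mc A$--orbit of $\varepsilon'$. Computing degrees over one cusp of $O$ and one cusp of $\bar O$ gives
\[
m(O)=n_{\varepsilon'}\sum_{f'}i(f'),\qquad m(\bar O)=n_{\varepsilon'}\sum_{f'}i(\bar f'),
\]
where $f'$ runs over the oriented edges of $M'$ in that orbit. So $i(e')/i(\bar e')=m(O)/m(\bar O)$, and $t$ is balanced. Proposition~\ref{prop:gluing} gives a common cover.
\end{proof}

\end{document}
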